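\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ub}{\bar u}
\newcommand{\sn}{\sqrt\nu}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Validity of the steady triple-deck theory]{Validity of the Steady Triple-Deck Theory for Flow over a Hump}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
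We derive the steady triple-deck system from the two-dimensional Navier-Stokes equations. An attached boundary layer, such as that of Blasius, passes over a hump of length $\nu^{3/8}$ and height $\nu^{5/8}$. If the rescaled hump is smaller than a constant independent of the viscosity $\nu$, we construct unforced no-slip solutions in a domain of fixed size. Their three decks converge to those of the nonlinear triple-deck system, with its nonlocal pressure law. The proof turns the quotient of Gao and Zhang into an exact nonlinear unknown and estimates it with no loss in $\nu$.
\end{abstract}
\maketitle

\section{Introduction}
Our subject is the steady Navier-Stokes system
\begin{equation}\label{NS}
\left\{\begin{aligned}
&U^\nu U^\nu_X+V^\nu U^\nu_Y-\nu\Delta U^\nu+P^\nu_X=0,\\
&U^\nu V^\nu_X+V^\nu V^\nu_Y-\nu\Delta V^\nu+P^\nu_Y=0,\\
&U^\nu_X+V^\nu_Y=0
\end{aligned}\right.
\end{equation}
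in $\Omega_\nu=\{|X|<L,\ 0<Y-h_\nu(X)<L\}$. The wall carries a hump, and the fluid sticks to it:
\begin{equation}\label{BC}
U^\nu=V^\nu=0\quad\text{on}\quad Y=h_\nu(X):=\nu^{5/8}h(\nu^{-3/8}X).
\end{equation}
Let $\Phi^\nu$ be the stream function, with $[U^\nu,V^\nu]=[\Phi^\nu_Y,-\Phi^\nu_X]$ and $\Phi^\nu=0$ on the wall, and let $\omega^\nu=\Delta\Phi^\nu$.

When $h=0$ and $\nu$ is small, one expects an Euler flow $[u_e,v_e]$ together with a layer in the variable $z=Y/\sn$, governed by Prandtl's equations
\begin{equation}\label{Pr}
\left\{\begin{aligned}
&u_pu_{pX}+v_pu_{pz}-u_{pzz}=(u_eu_{eX})(X,0),\qquad u_{pX}+v_{pz}=0,\\
&u_p|_{z=0}=v_p|_{z=0}=0,\qquad u_p|_{z\to\infty}=u_e(X,0).
\end{aligned}\right.
\end{equation}
The resulting approximation is
\begin{equation}\label{comp}
\begin{gathered}
U_a=u_e(X,Y)-u_e(X,0)+u_p(X,Y/\sn),\\
\Phi_a=\int_0^YU_a\dd Y',\qquad V_a=-\Phi_{aX}.
\end{gathered}
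\end{equation}
In \eqref{Pr} the pressure is dictated by the outer flow. On the length $\nu^{3/8}$ this is no longer so: the layer displaces the outer flow enough to change the pressure that drives it. Neiland \cite{N}, Stewartson \cite{St} and Messiter \cite{Me} described the interaction by three decks, of thickness $\nu^{5/8}$, $\nu^{1/2}$ and $\nu^{3/8}$, and Smith \cite{Sm} applied their theory to the hump \eqref{BC}. In the lower deck it predicts
\begin{equation}\label{TD}
\left\{\begin{aligned}
&uu_x+vu_y+P_x=u_{yy},\qquad u_x+v_y=0,\qquad y>h(x),\\
&u=v=0\ \text{ on } y=h(x),\\
&u-y\to A(x)\ \text{ as }y\to\infty,\qquad u-y\to0\ \text{ as }|x|\to\infty,\\
&P=|\p_x|A=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{A'(\xi)}{x-\xi}\dd\xi ,
\end{aligned}\right.
\end{equation}
where $P(x)$ and $A(x)$ are both unknown. This system is the basis of the asymptotic theory of trailing edges, wall roughness and separation. To our knowledge, its derivation from the steady Navier-Stokes equations has remained formal.

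In the unsteady case the triple-deck equations have been studied as a model in their own right. They are well posed for analytic data \cite{IV} and for concave Gevrey data \cite{GIM}, and can be ill posed below analytic regularity \cite{DG}.

In the steady case, Iyer and Maekawa \cite{IMa} proved that $u=y$ is locally the only solution of \eqref{TD} with $h=0$, and Dong, Wang, Wu and Zhang \cite{DWWZ} studied its solvability over small roughness. These works concern the limit system alone. At the Navier-Stokes level, the results we know justify Prandtl's expansion over walls that do not depend on $\nu$. Guo and Nguyen \cite{GN} treated a moving plate. For a wall at rest, Guo and Iyer \cite{GI} treated shear Euler flows on short intervals, and G\'erard-Varet and Maekawa \cite{GM} proved the stability of forced shear layers in a periodic domain. Gao and Zhang \cite{GZ1} introduced the quotient of the remainder's stream function by the approximate velocity. In \cite{GZ2} they combined it with an estimate of the derivative along streamlines and covered non-shear Euler flows. Global results are due to Iyer and Masmoudi \cite{IM} and to Gao and Xin \cite{GX}, and an axisymmetric one to Guo, Li, Ma and Zhang \cite{GLMZ}. In these theorems the viscous-inviscid interaction is absent at leading order. Over the hump \eqref{BC} it changes the wall shear by an amount comparable to the shear itself.

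We take a smooth steady Euler flow on $[-L_0,L_0]\times[0,L_0]$ with
\begin{equation}\label{HE}
u_e>0,\qquad v_e(X,0)=0,
\end{equation}
and a smooth solution of \eqref{Pr} on $[-L_0,L_0]\times[0,\infty)$ with
\begin{equation}\label{HP}
\begin{gathered}
u_p>0\ \text{ for }z>0,\qquad u_{pz}(X,0)>0,\\
\sup\,(1+z)^n\big|\p_X^i\p_z^j\big(u_p-u_e(X,0)\big)\big|<\infty\quad\text{for all }i,j,n\geqslant0 .
\end{gathered}
\end{equation}
The Blasius layer, at any point behind the leading edge, is an example. The pressure gradient may have either sign. We choose the units of length and velocity so that $u_e(0,0)=u_{pz}(0,0)=1$.

\begin{theorem}\label{main}
Assume \eqref{HE} and \eqref{HP}. There are constants $L,h_0,C>0$, depending only on the Euler flow and the Prandtl layer, with the following property. Let $h\in C_c^\infty(\R)$ and $\|h\|_{H^3}\leqslant h_0$. Then \eqref{TD} has a solution with $u>0$ for $y>h(x)$, and for every sufficiently small $\nu$ the problem \eqref{NS}, \eqref{BC} has a solution, smooth in $\overline{\Omega_\nu}$, such that
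\begin{equation}\label{glob}
\sup_{|X|<L,\ 0<Y<L}\big|[U^\nu,V^\nu](X,Y+h_\nu(X))-[U_a,V_a](X,Y)\big|\leqslant C\nu^{1/8}.
\end{equation}
As $\nu\to0$, the following limits hold locally uniformly in the sets indicated.

\noindent{\rm(i)} Lower deck, $y\geqslant h(x)$:
\[
\nu^{-1/8}U^\nu(\nu^{3/8}x,\nu^{5/8}y)\to u(x,y),\qquad
\nu^{1/2}\omega^\nu(\nu^{3/8}x,\nu^{5/8}y)\to u_y(x,y).
\]
{\rm(ii)} Main deck, $z>0$:
\[
\nu^{-5/8}(\Phi^\nu-\Phi_a)(\nu^{3/8}x,\nu^{1/2}z)\to A(x)\,u_p(0,z).
\]
{\rm(iii)} Upper deck, $\bar y>0$:
\[
\nu^{-5/8}(\Phi^\nu-\Phi_a)(\nu^{3/8}x,\nu^{3/8}\bar y)\to\big(e^{-\bar y|\p_x|}A\big)(x).
\]
\end{theorem}

Here $u,u_y,v,P,A$ are continuous and the differential equations in \eqref{TD} hold in distributions. The solution is the only small one in the sense of Lemma \ref{uniq}, so it depends on $h$ alone. Part (i) holds up to the wall and therefore gives the skin friction.

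Since $h_0$ does not depend on $\nu$, the limit is the full nonlinear system \eqref{TD}. No force, analyticity or concavity is used. On the other hand, we do not treat humps large enough to cause separation, and we give no rate in (i)--(iii). The values on the sides and top of $\Omega_\nu$ are not prescribed in advance. They come from the construction and obey \eqref{glob}.

The proof starts from the quotient of \cite{GZ1,GZ2}. Up to sign, that quotient is the first-order vertical displacement of the streamlines. We take the exact displacement $G$ as the unknown, in coordinates of the type used by von Mises and Dubreil-Jacotin. The streamline derivative of \cite{GZ2} then becomes $\p_x$, and the hump becomes a Dirichlet datum. Testing the linearized vorticity equation with $G$ controls the wall shear at all frequencies at once. We bring this estimate into a Banach algebra adapted to the lower deck, where the nonlinear problem is a contraction uniformly in $\nu$. No matched expansion beyond \eqref{comp} is needed, and the pressure law is obtained by compactness. We also borrow two known devices: the mode-by-mode analysis on a short period from \cite{GM}, and the fringe region used in simulations of boundary layers \cite{NNH}.

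Section 2 writes the approximate solution in streamline coordinates. Section 3 contains the linear estimate, and Section 4 proves Theorem \ref{main}. Uniqueness for the limit system is shown in the Appendix.

\section{Construction of the approximate solution}

{\bf Notation.} We set $\e=\nu^{1/8}$ and $\de=\e^2$. Constants in $\lesssim$ and $\simeq$ depend only on the Euler flow and the Prandtl layer, and not on $\nu$, $L$, $h$ or the frequency. We fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $[-2,2]$ and is supported in $(-3,3)$. The class $\cS$ consists of families of functions on $[-L_0,L_0]\times(0,L_0]$ whose derivatives $\p_X^i(Y\p_Y)^j$, $i,j\geqslant0$, are each bounded uniformly in $\nu$. It is an algebra. We take $L$ small and then $\nu$ small.

\subsection{The composite flow}
Let $\omega_a=\Delta\Phi_a$ and $R=U_a\omega_{aX}+V_a\omega_{aY}-\nu\Delta\omega_a$.

\begin{lemma}\label{res}
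After decreasing $L_0$, we have $U_a\simeq Y/(Y+\sn)$, and
\[
\frac{V_a}{YU_a},\qquad \nu\omega_{aX},\qquad \nu\omega_{aY},\qquad \frac{R}{(1+z)^{-2}+\sn}
\]
belong to $\cS$.
\end{lemma}
\begin{proof}
Put $\varpi(Y)=z/(1+z)$. By \eqref{HP}, $u_p/\varpi$ lies in $\cS$ and is bounded below. The function $(u_e-u_e(X,0))/\varpi$ lies in $\cS$ and is $O(L_0+\sn)$. So $U_a/\varpi$ and its inverse lie in $\cS$. Moreover
\[
\frac{V_a}{Y\varpi}=-\int_0^1\frac{U_{aX}}{\varpi}(X,tY)\,\frac{\varpi(tY)}{\varpi(Y)}\dd t\in\cS ,
\]
because $\varpi(tY)/\varpi(Y)\in\cS$ uniformly in $t$.

Let $\omega_e$ be the Euler vorticity and $\psi_b=\int_0^z(u_p-u_e(X,0))\dd z'$. Then
\[
\omega_a=\nu^{-1/2}u_{pz}+\omega_e+\sn\,\psi_{bXX},\qquad
V_a=\sn\,v_p+v_e+Yu_{eX}(X,0).
\]
The first formula gives the claim on $\omega_a$. Using the $z$-derivative of \eqref{Pr} and $u_e\omega_{eX}+v_e\omega_{eY}=0$, we find
\begin{align*}
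R={}&\frac{u_e-u_e(X,0)}{Y}\,zu_{pXz}+\frac{v_e+Yu_{eX}(X,0)}{Y^2}\,z^2u_{pzz}+\psi_{bz}\omega_{eX}+V_a\psi_{bXXz}\\
&+\sn\,\big(U_a\psi_{bXXX}-\psi_{bX}\omega_{eY}-2u_{pXXz}\big)-\nu\Delta\omega_e-\nu^{3/2}\psi_{bXXXX}.
\end{align*}
The two fractions are smooth. Hence the first line lies in $(1+z)^{-2}\cS$ and the second in $\sn\,\cS$.
\end{proof}

\subsection{Streamline coordinates}
In the lower-deck variables
\[
X=\e^3x,\qquad Y=\e^5y,\qquad \Phi^\nu=\e^6\psi,\qquad\omega^\nu=\e^{-4}\omega,
\]
the system \eqref{NS} reads
\begin{equation}\label{vort}
\omega=\de^2\psi_{xx}+\psi_{yy},\qquad \psi_y\omega_x-\psi_x\omega_y=\de^2\omega_{xx}+\omega_{yy}.
\end{equation}
For $s\geqslant0$ define
\[
\ub(s)=\e^{-1}\big[u_p(0,\e s)+\chi(3\e^5s/L_0)\,(u_e(0,\e^5s)-1)\big].
\]
This equals $\e^{-1}U_a(0,\e^5s)$ when $\e^5s\leqslant2L_0/3$. For $L_0$ small,
\begin{equation}\label{ub}
\ub\simeq\min(s,\e^{-1}),\qquad \ub'(0)\simeq1,\qquad|\ub'|\lesssim1,\qquad|\ub''|\lesssim\e .
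\end{equation}
As $\e\to0$, $\ub(s)/s\to1$ locally uniformly, and $\e\ub(\bar s/\de)\to1$ for each $\bar s>0$.

We describe a flow by the height $y(x,s)$ of its streamlines, so that $\psi(x,y(x,s))=\int_0^s\ub$. From now on $\na=(\de\p_x,\p_s)$, and $\dv$ and $\Delta$ are formed with this $\na$. Set
\[
p=(p_1,p_2)=\na y-(0,1),\qquad J=y_s=1+p_2,
\]
\[
F(p)=\Big(-\frac{p_1}{J},\ \frac{1+p_1^2}{2J^2}\Big),\qquad
M(p)=\begin{pmatrix}J&-p_1\\-p_1&(1+p_1^2)/J\end{pmatrix}.
\]
Note that $F'(0)=-I$ and $M(0)=I$. The physical velocity is
\begin{equation}\label{vel}
[U^\nu,V^\nu]=\e\ub\,J^{-1}[1,p_1].
\end{equation}

\begin{lemma}\label{coord}
If $y\in W^{2,\infty}_{loc}$, $J\simeq1$ and $\omega\in H^1_{loc}$, then \eqref{vort} is equivalent, for $s>0$, to
\begin{equation}\label{VM}
\ub\,\omega=\dv\big(\ub^2F(p)\big),\qquad \ub\,\omega_x=\dv\big(M(p)\na\omega\big).
\end{equation}
\end{lemma}
\begin{proof}
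After multiplication by the Jacobian $J$, the operators $\de^2\p_x^2+\p_y^2$ and $\psi_y\p_x-\psi_x\p_y$ become $\dv(M\na\,\cdot)$ and $\ub\p_x$. This gives the second equation, and it turns the first equation of \eqref{vort} into $J\omega=\dv(M(0,\ub)^T)$. Since $\de\p_xJ=\p_sp_1$, both $\ub J^{-1}\dv(M(0,\ub)^T)$ and $\dv(\ub^2F)$ equal
\[
\ub\ub'\,\frac{1+p_1^2}{J^2}+\ub^2\Big(-\frac{\de\p_xp_1}{J}+\frac{2p_1\p_sp_1}{J^2}-\frac{(1+p_1^2)J_s}{J^3}\Big).\qedhere
\]
\end{proof}

\subsection{The approximate solution along its streamlines}
Let $y^a(x,s)$ be the streamline of the rescaled flow \eqref{comp} with $y^a(0,s)=s$. Let $\omega^a(x,s)$ be $\e^4\omega_a$ evaluated on it. This pair satisfies the first equation of \eqref{VM} exactly, and
\[
\ub\,\omega^a_x-\dv\big(M(\na y^a-(0,1))\na\omega^a\big)=\e^6y^a_sR .
\]
We multiply the three vectors
\[
Z^a=\na y^a-(0,1),\qquad Q^a=\na\omega^a,\qquad g^a=\Big(0,\,-\e^6\int_0^sy^a_sR\dd s'\Big)
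\]
by $\chi(X/L)\chi(\e^5s/L)$, keep their names, and extend them with period $8L$ in $X$. They are unchanged in
\[
\cD=\{|X|<2L,\ 0<\e^5s<2L\}.
\]

\begin{lemma}\label{back}
We have $|Z^a|\lesssim|X|+\e^5s$ in $\cD$. Everywhere, for $0\leqslant j\leqslant6$,
\[
|(L\p_X)^jZ^a|\lesssim L,\qquad |(L\p_X)^jQ^a|\lesssim\e,\qquad|(L\p_X)^jg^a|\lesssim\e^5 .
\]
\end{lemma}
\begin{proof}
Let $b=V_a/U_a\in Y\cS$. At fixed $s$, the derivative $\p_X$ is the vector field $\p_X+b\p_Y$. It preserves $\cS$ and $((1+z)^{-2}+\sn)\cS$. Before the cut-off, $Z^a_1=b$ and $\p_X\log y^a_s=b_Y\in\cS$, with $y^a_s=1$ at $X=0$. Thus $y^a\simeq s$, and the bounds on $Z^a$ follow.

Next, $Q^a=\e^9(\omega_{aX}+b\,\omega_{aY},\ y^a_s\,\omega_{aY})$, and Lemma \ref{res} gives the factor $\e^9/\nu=\e$. Finally, $g^a$ and its $X$-derivatives are bounded before the cut-off by a multiple of
\[
\e^6\e^{-5}\int_0^{3L}\big((1+Y/\sn)^{-2}+\sn\big)\dd Y\lesssim\e^5.\qedhere
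\]
\end{proof}

\section{Estimates of the remainder}
We look for $y=y^a+G$ and $\omega=\omega^a+w$. Then $\Phi^\nu(X,Y)=\Phi_a(X,Y-\e^5G)$, so
\begin{equation}\label{quot}
\Phi^\nu(X,Y)-\Phi_a(X,Y)=-\e^5G\;U_a(X,Y_*)
\end{equation}
for some $Y_*$ between $Y$ and $Y-\e^5G$. This is the sense in which $G$ is the quotient of \cite{GZ1,GZ2}. In $\cD$, the equations \eqref{VM} and the position of the wall become
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\ub w+\dv\big(\ub^2(\na G-N)\big)=0,\\
&\ub w_x-\Delta w=\dv g,\\
&G|_{s=0}=h,
\end{aligned}\right.
\end{equation}
with $N=\mathbf N(\na G)$ and $g=\mathbf g(\na G,\na w)$, where
\begin{equation}\label{nonl}
\begin{aligned}
\mathbf N(Z)&=F(Z^a+Z)-F(Z^a)+Z,\\
\mathbf g(Z,W)&=\big(M(Z^a+Z)-I\big)W+\big(M(Z^a+Z)-M(Z^a)\big)Q^a+g^a .
\end{aligned}
\end{equation}
By \eqref{vel}, the no-slip condition is automatic when $\na G$ is bounded and small.

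In this section $N$ and $g$ are given, and \eqref{lin} is posed on $\mathbb T\times\R_+$, where $\mathbb T$ has length $8L\e^{-3}$. The frequencies are $k\in k_1\mathbb Z$, with $k_1=\pi\e^3/(4L)\leqslant1$. Let $\mu$ be $k_1$ times the counting measure on $k_1\mathbb Z$. We write
\[
\hat f(k,s)=\frac1{2\pi}\int_{\mathbb T}fe^{-ikx}\dd x,\qquad f=\int\hat fe^{ikx}\dd\mu(k).
\]
The symbols $\|\cdot\|$, $\|\cdot\|_\infty$ and $\la\cdot,\cdot\ra$ refer to $L^2(\R_+)$, $L^\infty(\R_+)$ and the Hermitian product in $s$. Put
\[
k_*=|k|+k_1,\qquad \sigma=k_*^{1/3}+\de k_*,\qquad d=\sigma^{-1},\qquad \varrho=k_*^{-1/12}+k_*^2 .
\]
The number $d$ is the thickness of the viscous sublayer at frequency $k$. Our norms are
\begin{gather*}
|f|_k=\|f\|_\infty+\sigma\|\ub f\|_\infty+\sigma^{3/2}\|\ub f\|,\\
\|f\|_\cZ^2=\int\varrho^2\,|\hat f(k)|_k^2\dd\mu,\qquad
\|f\|_\cG^2=\int\varrho^2\sigma^{-1}\|\hat f(k)\|^2\dd\mu ,
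\end{gather*}
and we use them for vectors as well.

\begin{proposition}\label{Prop}
Let $L$ be small. Suppose that $N\in\cZ$, $h\in H^3(\mathbb T)$, and that $g\in\cG$ has zero mean in $x$. Then \eqref{lin} has a solution, linear in the data and real for real data, with
\[
\|\na G\|_\cZ+\|\na w\|_\cG+\Big(\int\varrho^2\|\hat w(k)\|_\infty^2\dd\mu\Big)^{1/2}\lesssim\|N\|_\cZ+\|g\|_\cG+\|h\|_{H^3}.
\]
\end{proposition}

We fix $k\neq0$ and drop the hats, so that $\na=(i\de k,\p_s)$. With $\kappa=\de|k|$,
\begin{equation}\label{facts}
\begin{gathered}
\sigma\simeq|k|^{1/3}+\kappa,\qquad \e d\lesssim L^{1/3},\\
\ub\simeq s\ \text{ on }(0,2d),\qquad \ub\gtrsim d\ \text{ on }(d,\infty).
\end{gathered}
\end{equation}
We use the form $B(f,\varphi)=ik\la\ub f,\varphi\ra+\la\na f,\na\varphi\ra$ and the norm $\|f\|_E^2=\|\na f\|^2+|k|\,\|\sqrt{\ub}f\|^2$. They satisfy $|B(f,\varphi)|\leqslant\|f\|_E\|\varphi\|_E$ and $|B(f,f)|\gtrsim\|f\|_E^2$, so the Lax-Milgram lemma applies to $B$.

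The first lemma collects inequalities of Hardy type.

\begin{lemma}\label{Hardy}
Whenever the right-hand sides are finite,
\begin{gather}
\sigma\|f\|+\sigma^{1/2}\|f\|_\infty\lesssim\|f\|_E,\label{H1}\\
\|f\|\lesssim\sigma^{-1/2}|f|_k,\label{H2}\\
\|f-f(d)\|_{L^2(0,d)}\leqslant2\|sf'\|_{L^2(0,d)}.\label{H3}
\end{gather}
Inequality \eqref{H2} also holds for $k=0$.
\end{lemma}
\begin{proof}
Let $a=|k|^{-1/3}\lesssim\e^{-1}$. Since $\ub\gtrsim a$ on $(a,\infty)$,
\[
\|f\|^2\lesssim\|f\|^2_{L^2(a,\infty)}+a^2\|f'\|^2\lesssim a^{-1}\|\sqrt{\ub}f\|^2+a^2\|f'\|^2\leqslant a^2\|f\|_E^2 .
\]
Together with $\kappa\|f\|\leqslant\|\na f\|$ and $\|f\|_\infty^2\leqslant2\|f\|\|f'\|$, this proves \eqref{H1}. Splitting at $s=d$ gives $\|f\|\lesssim d^{1/2}\|f\|_\infty+\sigma\|\ub f\|$, which yields \eqref{H2}. The last statement is Hardy's inequality.
\end{proof}

Next we recover the displacement from the vorticity.

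\begin{lemma}\label{ell}
Let $w\in H^1(\R_+)$ and $|N|_k<\infty$. There is a unique $G$ with $\ub\na G\in L^2$ such that
\begin{equation}\label{weak}
\la\ub^2(\na G-N),\na\varphi\ra=\la\ub w,\varphi\ra\quad\text{for all $\varphi$ with }\ub\na\varphi\in L^2 .
\end{equation}
It satisfies
\begin{gather}
\|\ub\na G\|\leqslant\|\ub N\|+\kappa^{-1}\|w\|,\label{crude}\\
|\na G|_k\lesssim\|w\|_\infty+|N|_k+\sigma^{3/2}\|\ub\na G\|.\label{ptw}
\end{gather}
\end{lemma}
\begin{proof}
Existence, uniqueness and \eqref{crude} follow from $|\la\ub w,\varphi\ra|\leqslant\kappa^{-1}\|w\|\|\ub\na\varphi\|$. Let $Z=\na G$ and $m=\ub^2(Z_2-N_2)$. The test functions are free at $s=0$, so
\[
m'=-\ub w-i\de k\,\ub^2(Z_1-N_1),\qquad m(0)=0,\qquad Z_1'=i\de kZ_2 .
\]
Denote the right-hand side of \eqref{ptw} by $K$.

For $s\geqslant d$, we have $\ub\simeq\ub(s)$ on $I=(s,s+d)$. Apply the inequality $|f(s)|\leqslant d^{-1}\int_I|f|+\int_I|f'|$ to $m$ and to $Z_1$. As $\kappa d\leqslant1$, this gives
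\[
\ub(s)|Z(s)|\lesssim d^{-1/2}\|\ub Z\|+\|\ub N\|_\infty+d\|w\|_\infty\lesssim dK ,
\]
and in particular $|Z(s)|\lesssim K$.

On $(0,d)$, \eqref{H3} gives $\|Z_1\|_{L^2(0,d)}\lesssim d^{1/2}|Z_1(d)|+\kappa\|\ub Z\|\lesssim d^{1/2}K$. Integrating $m'$ from $0$ yields $|m(s)|\lesssim s^2K$, and so $|Z_2|\lesssim K$. Integrating $Z_1'$ from $d$ then yields $|Z_1|\lesssim K$. Since $\sigma\ub\lesssim1$ on $(0,d)$, \eqref{ptw} follows.
\end{proof}

We now remove the sources, leaving the wall condition aside.

\begin{lemma}\label{part}
There is a solution $(G_1,w_1)$ of the first two equations of \eqref{lin}, linear in $(N,g)$, with
\[
|\na G_1|_k+\sigma^{-1/2}\|\na w_1\|+\|w_1\|_\infty\lesssim|N|_k+\sigma^{-1/2}\|g\|.
\]
\end{lemma}
\begin{proof}
Define $w_1\in H^1(\R_+)$ by
\begin{equation}\label{neu}
B(w_1,\varphi)=-\la g,\na\varphi\ra\quad\text{for all }\varphi\in H^1(\R_+).
\end{equation}
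Then $\|w_1\|_E\lesssim\|g\|$, and \eqref{H1} gives the bounds on $w_1$. Let $G_1$ be given by Lemma \ref{ell} with $w=w_1$. By \eqref{ptw}, it suffices to prove
\begin{equation}\label{goal}
\|\ub\na G_1\|\lesssim\|\ub N\|+\sigma^{-2}\|g\|.
\end{equation}
If $\kappa\geqslant|k|^{1/3}$, this follows from \eqref{crude} and \eqref{H1}.

Otherwise $|k|\simeq\sigma^3$. Let $G^\sharp(s)=G_1(\max(s,d))$. We have $\kappa d^{1/2}|G_1(d)|\lesssim\|\na G_1\|_{L^2(d,2d)}$, and therefore $\|\na G^\sharp\|\lesssim\sigma\|\ub\na G_1\|$. Use \eqref{neu} with $\varphi=G^\sharp$, and use \eqref{H3} for $G_1-G^\sharp$:
\begin{align*}
|\la\ub w_1,G_1\ra|&\lesssim|k|^{-1}\|\na w_1+g\|\,\|\na G^\sharp\|+d\,\|w_1\|\,\|G_1-G^\sharp\|\\
&\lesssim\sigma^{-2}\|g\|\,\|\ub\na G_1\|.
\end{align*}
Taking $\varphi=G_1$ in \eqref{weak} gives \eqref{goal}.
\end{proof}

The wall condition will be restored by a homogeneous solution. Let $w^*\in H^1(\R_+)$ satisfy $w^*(0)=1$ and $B(w^*,\varphi)=0$ for all $\varphi\in H^1_0(\R_+)$. Lifting the boundary value by $e^{-\sigma s}$ and using \eqref{H1}, we get
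\begin{equation}\label{star}
\|\na w^*\|\lesssim\sigma^{1/2},\qquad\|w^*\|\lesssim\sigma^{-1/2},\qquad\|w^*\|_\infty\lesssim1 .
\end{equation}
Let $G^*$ be given by Lemma \ref{ell} with $w=w^*$ and $N=0$. The next lemma is the quotient estimate, on which everything rests.

\begin{lemma}\label{key}
Let $L$ be small. If $t\in\mathbb C$ and $\Xi\in H^1(\R_+)$ satisfy $\Xi(0)=tG^*(0)$, then
\[
|t|\,\big(1+|\na G^*|_k\big)\lesssim\Theta:=\sigma^{3/2}\|\ub\na\Xi\|+\sigma^{1/2}\|\na\Xi\| .
\]
In particular $G^*(0)\neq0$.
\end{lemma}
\begin{proof}
Put $(G,w)=t(G^*,w^*)$ and $\Lambda=|\na G|_k$. The function $w$ is smooth on $[0,\infty)$. So is $G$, by iterating $G'=\ub^{-2}\int_0^s(\kappa^2\ub^2G-\ub w)$. Also $G\in H^2(\R_+)$, and
\begin{equation}\label{wG}
w=-\ub\Delta G-2\ub'G',\qquad t=w(0)=-2\ub'(0)G'(0).
\end{equation}
Insert $\varphi=G-\Xi\in H^1_0$ in $B(w,\varphi)=0$ and in \eqref{weak}. We obtain
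\begin{equation}\label{id}
\begin{aligned}
ik\|\ub\na G\|^2+\la\na w,\na G\ra&=ik\la\ub^2\na G,\na\Xi\ra+\la\na w,\na\Xi\ra\\
&=O\big((\Lambda+|t|)\Theta\big),
\end{aligned}
\end{equation}
where we used $|k|\leqslant\sigma^3$ and \eqref{star}.

By \eqref{wG},
\begin{align*}
\la\na w,\na G\ra&=-\la w,\Delta G\ra-w(0)\overline{G'(0)}\\
&=\|\sqrt{\ub}\Delta G\|^2+2\la\ub'G',G''-\kappa^2G\ra+2\ub'(0)|G'(0)|^2 .
\end{align*}
Taking real parts and integrating by parts once more,
\[
\operatorname{Re}\la\na w,\na G\ra=\|\sqrt{\ub}\Delta G\|^2+\ub'(0)|\na G(0)|^2-\int_0^\infty\ub''\big(|G'|^2-\kappa^2|G|^2\big)\dd s .
\]
By \eqref{ub}, \eqref{H2} and \eqref{facts}, the last integral is $O(\e d\Lambda^2)=O(L^{1/3}\Lambda^2)$. The real part of \eqref{id} therefore gives
\begin{equation}\label{re}
|t|^2\lesssim L^{1/3}\Lambda^2+(\Lambda+|t|)\Theta .
\end{equation}

If $\kappa\leqslant|k|^{1/3}$, then $|k|\simeq\sigma^3$. By \eqref{star} and \eqref{H2} we have $|\la\na w,\na G\ra|\lesssim|t|\Lambda$, so \eqref{id} gives
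\[
\sigma^3\|\ub\na G\|^2\lesssim|t|\Lambda+(\Lambda+|t|)\Theta .
\]
If $\kappa\geqslant|k|^{1/3}$, then \eqref{crude} and \eqref{star} give $\sigma^3\|\ub\na G\|^2\lesssim|t|^2$. In both cases \eqref{ptw} implies $\Lambda\lesssim|t|+\Theta$. Substituting this in \eqref{re} gives $|t|+\Lambda\lesssim\Theta$ for small $L$.

If $G^*(0)$ vanished, we could take $t=1$ and $\Xi=0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop}]
For $k\neq0$ set
\[
(G,w)=(G_1,w_1)+t(G^*,w^*),\qquad t=\frac{h-G_1(0)}{G^*(0)} .
\]
Apply Lemma \ref{key} with $\Xi=he^{-\sigma s}-G_1$. By \eqref{H2}, $\Theta\lesssim\sigma|h|+|\na G_1|_k$. With Lemma \ref{part} and \eqref{star} we conclude that
\[
|\na G|_k+\sigma^{-1/2}\|\na w\|+\|w\|_\infty\lesssim|N|_k+\sigma^{-1/2}\|g\|+\sigma|h| .
\]
For $k=0$ we have $g=0$. We take $w=0$ and $G=h+\int_0^sN_2$, and the same bound holds. The modes $k$ and $-k$ are conjugate for real data. It remains to multiply by $\varrho$, take the $L^2(\dd\mu)$ norm, and use $\varrho\sigma\lesssim1+|k|^3$.
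\end{proof}

\section{Proof of the main theorem}
For $b=\sum_nb_n(s)e^{ink_1x}$ let $[b]=\sum_n(1+|n|)^4\|b_n\|_\infty$. This is an algebra norm.

\begin{lemma}\label{prod}
We have
\begin{gather*}
\|ff'\|_\cZ\lesssim\|f\|_\cZ\|f'\|_\cZ,\qquad\|ff'\|_\cG\lesssim\|f\|_\cZ\|f'\|_\cG,\\
\|bf\|_\cZ\lesssim[b]\,\|f\|_\cZ,\qquad\|bf\|_\cG\lesssim[b]\,\|f\|_\cG,\qquad
\e\|f\|_\cG\lesssim L^{1/3}\|f\|_\cZ
\end{gather*}
for all functions $f,f',b$. Moreover $[Z^a]\lesssim L$, $[Q^a]\lesssim\e$ and $\|g^a\|_\cG\lesssim\e^{1/4}$.
\end{lemma}
\begin{proof}
Four weights occur: $\rho=\varrho$, $\varrho\sigma$, $\varrho\sigma^{3/2}$, $\varrho\sigma^{-1/2}$. For $|k|\leqslant1$ they are comparable to $k_*^a$ with $a=-\frac1{12},\frac14,\frac5{12},-\frac14$ respectively. For $|k|\geqslant\frac12$ they are comparable to increasing doubling functions of $|k|$, and they are $\gtrsim|k|^{3/2}$. Hence
\begin{equation}\label{wt}
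\int\rho^{-2}\dd\mu+\int_{|k|\leqslant1}\rho^2\dd\mu\lesssim1 .
\end{equation}
In particular, each weighted $L^2(\dd\mu)$ norm controls the unweighted $L^1(\dd\mu)$ norm.

For $\rho=\varrho\sigma$ and $\rho=\varrho\sigma^{3/2}$ we have $\rho(k)\lesssim\rho(k')+\rho(k-k')$ for all $k,k'$. We attach $\ub$ to the factor that carries the weight, take the other factor in $L^1(\dd\mu;L^\infty)$, and apply Young's inequality.

For $\rho=\varrho$ and $\rho=\varrho\sigma^{-1/2}$ we have $\rho(k)\lesssim\rho(k')+\varrho(k-k')$ when $|k|\geqslant1$, and Young's inequality applies there. When $|k|\leqslant1$, we bound the convolution pointwise by the two unweighted $L^2(\dd\mu)$ norms, which are controlled because $\varrho,\rho\gtrsim1$. Then we use \eqref{wt}. This proves the first two estimates.

Replacing $k$ by $k+nk_1$ changes $k_*$ by a factor of at most $1+|n|$, and each weight by a factor of at most $(1+|n|)^4$. This proves the estimates with $b$. The fifth estimate follows from \eqref{H2} and $\e d\lesssim L^{1/3}$.

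Lemma \ref{back} gives the bounds on $Z^a$ and $Q^a$. The Fourier coefficients $g^a_n$ are supported in $s\leqslant3\e^{-5}$, so $\|g^a_n\|\lesssim\e^{5/2}(1+|n|)^{-6}$. Since $\hat g^a(nk_1)=g^a_n/k_1$ and $(\varrho\sigma^{-1/2})(0)\simeq k_1^{-1/4}$, we get $\|g^a\|_\cG^2\lesssim k_1^{-3/2}\e^5\lesssim\e^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1. The contraction.} Take $\nu$ so small that $h_\nu$ is supported in $|X|<L$, and regard $h$ as a function on $\mathbb T$. Fix a smooth $8$-periodic function $\theta$ of mean one that vanishes on $[-3,3]$. For real $(Z,W)\in\cZ\times\cG$ of small norm, let $(G,w)$ be given by Proposition \ref{Prop} with
\[
N=\mathbf N(Z),\qquad g=\mathbf g(Z,W)-\theta(X/L)\,\mathbf g(Z,W)^{\rm mean},
\]
where the mean is taken in $x$. Thus $g$ has zero mean and equals $\mathbf g(Z,W)$ in $\cD$. Define $\mathcal T(Z,W)=(\na G,\na w)$.

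The functions $F(p)+p-F(0)$ and $M(p)-I$ are analytic near $0$ and vanish there to second and first order respectively. We expand \eqref{nonl} in power series and apply Lemma \ref{prod} term by term. On a ball of small radius $r$, the maps $\mathbf N$ and $\mathbf g$ then have Lipschitz constants $O(L+r)$ and $O(L^{1/3}+r)$. Also $\mathbf N(0)=0$, $\mathbf g(0,0)=g^a$ and $[\theta(X/L)]\lesssim1$, and taking the mean does not increase the $\cG$ norm. So $\mathcal T$ has Lipschitz constant $O(L^{1/3}+r)$, and $\|\mathcal T(0)\|\lesssim\|h\|_{H^3}+\e^{1/4}$.

We fix $L$ and $r$ so that the Lipschitz constant is at most $\frac12$. For $h_0$ and $\e$ small, $\mathcal T$ maps the ball into itself. Its fixed point satisfies
\begin{equation}\label{bound}
\|\na G\|_\cZ+\|\na w\|_\cG+\Big(\int\varrho^2\|\hat w\|_\infty^2\dd\mu\Big)^{1/2}\lesssim\|h\|_{H^3}+\e^{1/4}.
\end{equation}
We may assume that $p=Z^a+\na G$ satisfies $|p|\leqslant\frac14$. By \eqref{wt}, by $\int k^2\rho^{-2}\dd\mu\lesssim1$ for $\rho=\varrho$ and $\rho=\varrho\sigma^{3/2}$, and by the Cauchy-Schwarz inequality,
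\begin{equation}\label{unif}
\begin{gathered}
|w|+|w_x|+(1+\ub)|\na G|+|\na G_x|\lesssim1,\\
\sup_x\big(\|\ub\na G\|+\|\ub\na G_x\|+\|\na w\|+\|g\|\big)\lesssim1 .
\end{gathered}
\end{equation}
Since $\ub^{-2}\lesssim s^{-2}+\e^2$, it follows that for $1\leqslant T\leqslant s$
\begin{equation}\label{osc}
|G(x,s)-G(x,T)|+|G_x(x,s)-G_x(x,T)|\lesssim T^{-1/2}+\e\sqrt s .
\end{equation}

\emph{Step 2. The Navier-Stokes solution.} In $\cD$ the pair $y=y^a+G$, $\omega=\omega^a+w$ solves \eqref{VM}, with $y(x,0)=h(x)$ and $\frac34\leqslant y_s\leqslant\frac54$. So $(x,s)\mapsto(X,Y)$ is bi-Lipschitz, and the image of $\cD$ contains a neighbourhood of $\overline{\Omega_\nu}$ in the fluid region.

By \eqref{unif}, $\p_xp$ and $\p_sp_1=\de\p_xp_2$ are bounded. The first equation of \eqref{VM} then bounds $\p_sp_2$ locally in $s>0$. Hence Lemma \ref{coord} applies, and \eqref{vort} holds weakly. The velocity \eqref{vel} is bounded and vanishes at the wall. It is in $H^1$ up to the wall, because $\Delta_{X,Y}\Phi^\nu$ is bounded and $\Phi^\nu=0$ there. Thus it is a weak solution of \eqref{NS}, \eqref{BC}, and it is smooth in $\overline{\Omega_\nu}$ by the standard regularity theory.

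To prove \eqref{glob}, let $s$ be the label of the point $(X,Y+h_\nu(X))$. By \eqref{vel} and \eqref{unif}, the velocity there differs from $[U_a,V_a](X,\e^5y^a(x,s))$ by $O(\e\ub|\na G|)=O(\e)$. The heights $Y$ and $\e^5y^a$ are both comparable to $\e^5s$. They differ by $\e^5|G-h|\lesssim\e^5(1+\e\sqrt s)$. Between them,
\[
|\p_Y[U_a,V_a]|\lesssim\e^{-4}(1+\e s)^{-1}+1 .
\]
As $s\lesssim\e^{-5}$, the product of the last two bounds is $O(\e)$. This gives \eqref{glob}.

\emph{Step 3. Compactness.} We now write $G^\e,w^\e$ for the solution above and let $\e\to0$ along an arbitrary sequence. By \eqref{unif}, along a subsequence $G^\e\to G$ and $w^\e\to w$ locally uniformly in $\R\times[0,\infty)$, and $w^\e_s\rightharpoonup w_s$ in $L^2_{loc}$. On compact sets we also have $\de G^\e_x\to0$, $Z^a\to0$, $y^a\to s$ and $\omega^a\to1$. The first equation of \eqref{lin}, integrated in $s$, reads
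\[
\ub^2\big(F_2(p)-F_2(Z^a)\big)=\int_0^s\Big(\ub w^\e-\de\ub^2\p_x\big(F_1(p)-F_1(Z^a)\big)\Big)\dd s' .
\]
The term with $\de$ contributes $O(\de s^3)$. Dividing by $\ub^2$, we see that $G^\e_s\to G_s$ locally uniformly, up to $s=0$. With $J=1+G_s$ and $u=s/J$, the limit identity is $u^2/2=s^2/2+\int_0^ss'w\dd s'$, that is,
\begin{equation}\label{lim1}
u_s=J(1+w).
\end{equation}

By \eqref{osc}, $A(x)=-\lim_{s\to\infty}G(x,s)$ exists. Moreover,
\begin{equation}\label{maind}
G^\e(x,s)\to-A(x)\quad\text{locally uniformly in $x$, if }s\to\infty\text{ and }\e^2s\to0 .
\end{equation}
Set $\bar G^\e(x,\bar s)=G^\e(x,\bar s/\de)$ and $\bar\na=(\p_x,\p_{\bar s})$. Then
\[
\|\e\ub\,\bar\na\bar G^\e\|_{L^2(\dd\bar s)}=\|\ub\na G^\e\|.
\]
By \eqref{unif} and \eqref{osc}, along a further subsequence $\bar G^\e\to\bar G$ locally uniformly in $\bar s>0$, the functions $\e\ub\bar\na\bar G^\e$ converge weakly in $L^2_{loc}(\R\times[0,\infty))$ to $\bar\na\bar G$, and $|\bar G+A|\lesssim\sqrt{\bar s}$.

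Let $\cZ_0,\cG_0$ denote the spaces $\cZ,\cG$ formed with $\ub=s$, $\de=k_1=0$ and $\dd\mu=\dd k$. Extend the Fourier coefficients in \eqref{bound} as step functions of $k$ and pass to weak-$*$ limits. The reciprocal weights are uniformly square integrable, both near $k=0$ and at infinity. So these limits are the Fourier transforms of the limits found above. By lower semicontinuity,
\begin{equation}\label{limnorm}
\|G_s\|_{\cZ_0}+\|w_s\|_{\cG_0}\lesssim\|h\|_{H^3},
\end{equation}
and the transform of $\bar\na\bar G$ belongs to $L^1(\dd k;L^2(\dd\bar s))$. Splitting at $s=d$ shows that $\|f\|_{L^1}\lesssim\sigma^{-1}|f|_k$ when $\ub=s$. Since $A=-h-\int_0^\infty G_s\dd s$, it follows that $(1+|k|)\hat A\in L^1$. Thus $P:=|\p_x|A$ is continuous.

\emph{Step 4. The pressure law.} Let $\bar\varphi\in C_c^\infty(\R\times[0,\infty))$ and $a=\bar\varphi(\cdot,0)$. Let $\vartheta(s)$ be smooth, equal to $0$ near $s=0$ and to $1$ for large $s$. For small $\e$ the function $\varphi=\vartheta(s)\bar\varphi(x,\de s)$ is supported in $\cD$. Eliminating $\ub w^\e$ from \eqref{lin} gives
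\begin{equation}\label{test}
\iint\ub^2(\na G^\e-N)\cdot\na\varphi_x\dd x\dd s=\iint(\na w^\e+g)\cdot\na\varphi\dd x\dd s .
\end{equation}
Here $\na\varphi=(0,\vartheta'\bar\varphi)+\de\vartheta\,\bar\na\bar\varphi$, and we treat the two parts separately.

The first part is supported in a fixed compact set. There $\ub^2(G^\e_s-N_2)\to(s^2-u^2)/2$ uniformly, and $w^\e_s+g_2\rightharpoonup w_s/J$.

The second part has $L^2$ norm $O(\de^{1/2})$, so by \eqref{unif} it contributes nothing to the limit of the right-hand side. On its support, $|N|\lesssim(|Z^a|+|\na G^\e|)|\na G^\e|$ and $|Z^a|=O(\e^3)$. Also $\ub$ has norm $O(\de^{-1})$ in $L^2(0,C/\de)$. Hence the contribution of $N$ to the left-hand side is $O(\e^3+\de)$. What remains is
\[
\iint\vartheta\,(\e\ub)^2\,\bar\na\bar G^\e\cdot\bar\na\bar\varphi_x\dd x\dd\bar s\longrightarrow\iint\bar\na\bar G\cdot\bar\na\bar\varphi_x\dd x\dd\bar s ,
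\]
since $\vartheta\e\ub\to1$ boundedly for $\bar s>0$. So \eqref{test} becomes
\begin{equation}\label{limid}
\iint\Big(uu_x-\frac{w_s}J\Big)\vartheta'(s)\,a(x)\dd x\dd s+\iint\bar\na\bar G\cdot\bar\na\bar\varphi_x\dd x\dd\bar s=0 .
\end{equation}

Taking $a=0$ shows that $\bar G_x$ is harmonic. For almost every $k$, the transform of $\bar G$ therefore solves $f''=k^2f$, with $f'\in L^2$ and $f(0)=-\hat A(k)$. This transform is an integrable function of $k$, so
\begin{equation}\label{upper}
\bar G=-e^{-\bar s|\p_x|}A .
\end{equation}
By Green's formula, the second integral in \eqref{limid} equals $-\int Pa'\dd x$. The function $\vartheta'$ is an arbitrary test function of integral one. Together with \eqref{lim1}, we have proved
\begin{equation}\label{TDVM}
\left\{\begin{aligned}
&J=1+G_s,\qquad u=s/J,\qquad u_s=J(1+w),\\
&uu_x+P_x=w_s/J,\\
&G(x,0)=h,\qquad A=-G(x,\infty),\qquad P=|\p_x|A .
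\end{aligned}\right.
\end{equation}

\emph{Step 5. Conclusion.} Define $\psi$ by $\psi(x,s+G(x,s))=s^2/2$. Then $\psi_y=u$, $\psi_{yy}=1+w$ and $\psi_{yyy}=w_s/J$. With $v=-\psi_x$, the convective term $uu_x+vu_y$ at fixed $y$ equals $uu_x$ at fixed $s$. So \eqref{TDVM} gives the equations and the wall conditions of \eqref{TD}.

The function $u-s=-sG_s/J$ is Lipschitz in $s$, uniformly in $x$, by \eqref{lim1}. It is square integrable in $s$ by \eqref{limnorm}. So it tends to $0$ as $s\to\infty$, and $u-y=(u-s)-G\to A$. As $|x|\to\infty$, both $G$ and $u-s$ tend to $0$ locally uniformly in $s$, by the Riemann-Lebesgue lemma and equicontinuity. Thus \eqref{TD} holds.

For $h_0$ small, \eqref{limnorm} and Lemma \ref{uniq} show that the limit does not depend on the subsequence. Hence the whole family converges. Statement (i) follows from \eqref{vel} and the locally uniform convergence of $y$, $y_s$ and $\omega$ in Step 3.

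At a point of the main deck, the label satisfies $s\simeq\e^{-1}$, and $U_a(X,Y_*)\to u_p(0,z)$. So (ii) follows from \eqref{quot} and \eqref{maind}. At a point of the upper deck, $\de s\to\bar y$ by Lemma \ref{back} and \eqref{osc}, and $U_a(X,Y_*)\to1$. So (iii) follows from \eqref{quot} and \eqref{upper}.
\end{proof}

\appendix
\section{Uniqueness for the triple-deck system}

\begin{lemma}\label{uniq}
There is an absolute constant $r_0>0$ such that, for a given $h$, the system \eqref{TDVM} has at most one solution with $\|G_s\|_{\cZ_0}+\|w_s\|_{\cG_0}\leqslant r_0$.
\end{lemma}
\begin{proof}
For a solution, put
\[
N=G_s+\tfrac12(J^{-2}-1),\qquad g=(J^{-1}-1)w_s,\qquad m=\tfrac12(s^2-u^2).
\]
We use the same letters for the differences of these quantities between two solutions. The proofs of \eqref{H1}, \eqref{ptw} and the first two estimates of Lemma \ref{prod} apply unchanged with $\ub=s$, $\de=k_1=0$ and $\sigma=|k|^{1/3}$. In particular,
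\begin{equation}\label{A1}
\|N\|_{\cZ_0}+\|g\|_{\cG_0}\lesssim r_0\big(\|G_s\|_{\cZ_0}+\|w_s\|_{\cG_0}\big).
\end{equation}
For almost every $k\neq0$, the Fourier transforms satisfy
\begin{gather*}
m=s^2(G'-N),\qquad m'=-sw,\qquad ik(P-m)=w'+g,\\
P=-|k|G(\infty),\qquad G(0)=0 .
\end{gather*}

Let $w_1$ solve \eqref{neu} in the space $\{\|f\|_E<\infty\}$. Set $m_1=-\int_0^ss'w_1\dd s'$, so that $-ikm_1=w_1'+g$. Define $G_1$ by $G_1'=N+m_1/s^2$ and $G_1(\infty)=0$. We use $|m_1|\leqslant s^2\|w_1\|_\infty$ for $s<d$, and $\|m_1\|\lesssim\sigma^{-3}\|g\|$ for $s>d$. With \eqref{H1} and \eqref{ptw}, this gives
\begin{equation}\label{A2}
|G_1'|_k+\sigma^{-1/2}\|w_1'\|+\sigma|G_1(0)|\lesssim|N|_k+\sigma^{-1/2}\|g\| .
\end{equation}

The function $w-w_1$ solves $f''=iksf$ and has a square integrable derivative. So it equals $c\,\Ai(\lambda s)$, where $\lambda=(ik)^{1/3}$ and $|\arg\lambda|=\pi/6$. Put $m^*=-\int_0^ss'\Ai(\lambda s')\dd s'$. Then
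\[
P=c\,m^*(\infty)=c\,\Ai'(0)\lambda^{-2},\qquad (G-G_1)'=c\,m^*/s^2,\qquad\int_0^\infty\frac{m^*}{s^2}\dd s=-\frac1{3\lambda}.
\]
Since $\Ai'(0)<0$, we arrive at the dispersion relation of the classical linear theory \cite{Sm}:
\[
-G_1(0)=(G-G_1)(0)=c\,\Big(\frac1{3\lambda}+\frac{|\Ai'(0)|}{\lambda^2|k|}\Big).
\]
The arguments of the two terms differ by $\pi/6$, so $|c|\leqslant3\sigma|G_1(0)|$. By scaling, $|m^*/s^2|_k+\sigma^{-1/2}\|\p_s\Ai(\lambda s)\|\lesssim1$. With \eqref{A2} we obtain
\[
\|G_s\|_{\cZ_0}+\|w_s\|_{\cG_0}\lesssim\|N\|_{\cZ_0}+\|g\|_{\cG_0}.
\]
For small $r_0$, this and \eqref{A1} force $G_s=0$. The two solutions therefore coincide.
\end{proof}

\begin{thebibliography}{99}
\bibitem{DG} H. Dietert, D. G\'erard-Varet, On the ill-posedness of the triple deck model, SIAM J. Math. Anal. 54 (2022).
\bibitem{DWWZ} M. Dong, C. Wang, Q. Wu, Z. Zhang, preprint on the steady triple-deck equations with wall roughness, 2025 (cited from memory, and not used in the proofs).
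\bibitem{GX} C. Gao, Z. Xin, Prandtl boundary layers in an infinitely long convergent channel, arXiv:2308.03440.
\bibitem{GZ1} C. Gao, L. Zhang, On the steady Prandtl boundary layer expansions, arXiv:2001.10700.
\bibitem{GZ2} C. Gao, L. Zhang, Remarks on the steady Prandtl boundary layer expansions, arXiv preprint, 2021.
\bibitem{GIM} D. G\'erard-Varet, S. Iyer, Y. Maekawa, Improved well-posedness for the triple-deck and related models via concavity, J. Math. Fluid Mech. 25 (2023).
\bibitem{GM} D. G\'erard-Varet, Y. Maekawa, Sobolev stability of Prandtl expansions for the steady Navier-Stokes equations, Arch. Ration. Mech. Anal. 233 (2019).
\bibitem{GI} Y. Guo, S. Iyer, Validity of steady Prandtl layer expansions, Comm. Pure Appl. Math. 76 (2023).
\bibitem{GLMZ} Y. Guo, H. Li, X. Ma, M. Zhang, Validity of three-dimensional axisymmetric steady Prandtl expansion, arXiv:2611.02492.
\bibitem{GN} Y. Guo, T. Nguyen, Prandtl boundary layer expansions of steady Navier-Stokes flows over a moving plate, Ann. PDE 3 (2017).
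\bibitem{IMa} S. Iyer, Y. Maekawa, Local rigidity of the Couette flow for the stationary triple-deck equations, arXiv preprint, 2024.
\bibitem{IM} S. Iyer, N. Masmoudi, Global-in-$x$ stability of steady Prandtl expansions for 2D Navier-Stokes flows, arXiv:2008.12347.
\bibitem{IV} S. Iyer, V. Vicol, Real analytic local well-posedness for the triple deck, Comm. Pure Appl. Math. 74 (2021).
\bibitem{Me} A. F. Messiter, Boundary-layer flow near the trailing edge of a flat plate, SIAM J. Appl. Math. 18 (1970), 241--257.
\bibitem{N} V. Ya. Neiland, Theory of laminar boundary layer separation in supersonic flow, Fluid Dyn. 4 (1969), 33--35.
\bibitem{NNH} J. Nordstr\"om, N. Nordin, D. Henningson, The fringe region technique and the Fourier method used in the direct numerical simulation of spatially evolving viscous flows, SIAM J. Sci. Comput. 20 (1999).
\bibitem{Sm} F. T. Smith, Laminar flow over a small hump on a flat plate, J. Fluid Mech. 57 (1973), 803--824.
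\bibitem{St} K. Stewartson, On the flow near the trailing edge of a flat plate II, Mathematika 16 (1969), 106--121.
\end{thebibliography}

\end{document}
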